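# On Instanton Counting for Fano Hypersurfaces in $CP^{N-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By degenerating rational curves into unions of lines, we show that on a very general hypersurface of degree $k=N-2$ or $k=N-1$ in $CP^{N-1}$, $N\ge 6$, the rational curves of each degree form an irreducible family of the expected dimension. These are the two cases of the Coskun–Harris–Starr conjecture left open by Riedl and Yang. As a consequence, the structure constants of the quantum cohomology ring count smooth rational curves in these cases. For $k=N-2$ we also show that the toric compactification of the space of maps is a reduced complete intersection, and we divide the correlation function $k^{kd+1}$ between its two components.

## 1 Introduction

Let $M_N^k$ be a smooth hypersurface of degree $k$ in $CP^{N-1}$, with hyperplane class $e$. The instantons of the sigma model on $M_N^k$, that is, the holomorphic maps from $CP^1$, behave differently in four ranges.

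A. $k\le N-3$: multiple covers have fewer moduli than expected.

B. $k=N-2$: multiple covers of lines have exactly the expected number of moduli.

C. $k=N-1$: they have more, although $M_N^k$ is still Fano.

D. $k\ge N$: $M_N^k$ is not Fano.

In cases A and B, Jinzenji [1] found from computations with $N\le 9$ that
$$\mathcal O_e^{N-1}=k^kq\,\mathcal O_e^{k-1},\qquad \Big\langle\prod_{j=1}^{a_d}\mathcal O_e(z_j)\Big\rangle=k^{kd+1}q^d,\qquad a_d:=(N-k)d+N-2.\tag{1}$$
He explained the bound $k\le N-2$ by the toric compactification. A map of degree $d$ is given by $N$ binary forms of degree $d$. It lands in $M_N^k$ when $kd+1$ equations of degree $k$ hold. These equations define a scheme $Q_d\subset CP^{N(d+1)-1}$, and $k^{kd+1}$ is their Bézout number. This explanation takes for granted that the equations are independent. It is also assumed in [1] that maps other than multiple covers are unobstructed.

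The relation (1) was proved by Beauville [2] for small $k$, and by Collino–Jinzenji [3] and Givental [4] in general. In case C it holds with $\mathcal O_e$ replaced by $\mathcal O_e+k!\,q$ [4]. These results concern deformation invariants. They do not tell us whether the moduli spaces have the expected dimension, or whether the invariants count curves.

That question is the subject of a conjecture of Coskun, Harris and Starr [5]. For a general Fano hypersurface $M=M_N^k$ with $N\ge5$, the smooth rational curves of degree $d$ should form an irreducible family of dimension
$$\rho_d:=(N-k)d+N-5,$$
and for $k\le N-2$ the evaluation map $\overline{\mathcal M}_{0,1}(M,d)\to M$ should be flat.

After work of Harris–Roth–Starr [6] and Beheshti–Kumar [7], Riedl and Yang [8] proved case A. In case B, Tseng [9] reached degrees up to about $(1-1/\sqrt2)N$. In cases B and C, the dimension of the family of smooth curves is known for $d\le k+2$ by regularity (see [9]). Cubic and quartic threefolds are treated in [5] and [10], and varieties of coindex three, including $M_6^4$, in [11]. The recent results of Jovinelly–Lehmann–Riedl [12] on general hypersurfaces again require $k\le N-3$. (Statements beyond case A are announced in preprints of Wang, such as [13]. Later work [9] treats these cases as open, and we do not use them.)

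In this paper we settle cases B and C in every degree. We write $R_d(M)$ for the set of integral curves of degree $d$ and geometric genus zero in $M$.

**Theorem 1.** *Let $N\ge6$. Let $M=M_N^k$ be general if $k=N-2$, and very general if $k=N-1$. For every $d\ge1$, $R_d(M)$ is irreducible of dimension $\rho_d$, and its general member is a smooth curve $C$ with $H^1(C,T_M|_C)=0$. If $k=N-2$, the evaluation map $\overline{\mathcal M}_{0,1}(M,d)\to M$ is flat.*

"Very general" means outside countably many proper closed subsets. For each fixed $d$, the conclusion therefore holds for general $M$.

**Theorem 2.** *Let $M$ be as in Theorem 1. Let $\Lambda_1,\dots,\Lambda_r$ be general linear subspaces of codimensions $\alpha_i\ge1$, with $\sum\alpha_i=\rho_d+r$. Then the genus zero, degree $d$ Gromov–Witten invariant of $e^{\alpha_1},\dots,e^{\alpha_r}$ is the number of tuples $(C,p_1,\dots,p_r)$, where $C\subset M$ is a smooth rational curve of degree $d$ and $p_i\in C\cap\Lambda_i$.*

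For $r=3$ these are the structure constants of the ring $H^*_{q,e}(M_N^k)$ of [1]. In particular, multiple covers contribute nothing to them even when $k=N-1$, a case left for further analysis in [1].

**Theorem 3.** *Let $N\ge6$ and $k=N-2$, and let $M$ be general. Then $Q_d$ is a reduced complete intersection. For distinct points $z_j\in CP^1$ and general hyperplanes $H_j$, $1\le j\le a_d$, exactly $k^{kd+1}$ maps $f:CP^1\to M$ of degree $d$ satisfy $f(z_j)\in H_j$ for all $j$. For $d\ge2$, $Q_d$ has two components, and these maps consist of $k^{kd+1}-\mu_d$ embeddings and $\mu_d$ covers of lines, where*
$$\mu_d=[\xi^{N-1}\eta^{N-2}]\ \frac{(\xi-\eta)\prod_{j=0}^k\big(j\xi+(k-j)\eta\big)}{(1-\xi)^{d+1}(1-\eta)^{d+1}}.\tag{2}$$

From [6] we take the induction by breaking and gluing curves. From [8] we take the idea of letting the hypersurface move while the curves break. In [8, 9] a bound for the codimension of bad hypersurfaces weakens at each degree, and in case B it runs out. We avoid this loss by degenerating a whole invariant family to unions of lines and counting parameters once, at the end. We work with cycles rather than stable maps, so branch points carry no moduli. This is what makes case C accessible.

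In section 2 we review facts about instantons. In section 3 we explain the degeneration to lines. In sections 4 and 5 we determine the dimension and prove irreducibility. In section 6 we return to correlation functions. The estimates on lines are collected in two appendices.

## 2 Instantons of the A-model

We work over $\mathbb C$ and put
$$n=N-1\ge5,\qquad \iota=N-k\in\{1,2\},\qquad \rho_d=\iota d+n-4.$$
Let $V$ be the space of forms of degree $k$ and $v=\dim\mathbb PV$. Let $M_F$ be the possibly singular hypersurface defined by $F\in\mathbb PV$. The group $G=GL(N)$ acts on everything.

Put $R_d=R_d(CP^n)$, and let $\overline R_d$ be its closure in the Chow variety. This is the image of $\overline{\mathcal M}_{0,0}(CP^n,d)$, so its members are connected cycles with rational components. We call the members of $\overline R_d\setminus R_d$ *broken*.

We will often count connected cycles as follows. Up to finitely many choices of multiplicities, a cycle is determined by its distinct components. Starting from any one of them, we can order these so that each meets an earlier one.

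A map $f:CP^1\to M$ is *free* if $f^*T_M$ is globally generated, and *very free* if $f^*T_M$ is ample. We use the following facts for general $M$. The first four are standard; see [14, II.1, II.3, II.7, V.4].

(F1) Every component of $R_d(M)$ has dimension at least $\rho_d$.

(F2) On the space of pointed free maps, evaluation is smooth of relative dimension $\iota d-2$. The non-free curves of degree at most $d$ lie in a proper closed subset of $M$. A general deformation of a free curve avoids any given subset of codimension two.

(F3) At a stable map whose components are all free, the moduli stack and the evaluation map are smooth, and the nodes can be smoothed independently. A general smoothing is free, and it is very free if one component is. A general very free map is an embedding.

(F4) The lines in $M$ form a smooth irreducible variety of dimension $\rho_1$, cut out transversally in the Grassmannian.

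(F5) For each $d\le n$, $M$ contains a smooth rational curve of degree $d$ with balanced normal bundle [15]. It is free if $\iota d\ge2$, and very free if $d=n$.

## 3 Strategy for Determination of the Dimension

We first put Mori's bend-and-break into a form which produces a divisor in a family of cycles (compare [8, Section 3]).

**Lemma 1.** *Let $Z$ be an irreducible projective variety and $z\mapsto C_z$ a morphism to $\overline R_d$ whose general value is integral. Let $W=\bigcup C_z$, and suppose that the image of $Z$ has dimension at least $2\dim W-1$. Then the broken cycles form a subset of $Z$ with a component $D$ of codimension one. Moreover, given a proper closed subset $W_0\subset W$, the general member of $D$ is a sum of two effective cycles, neither of which lies in $W_0$.*

**Proof of Lemma 1.** Let $Z'$ be the component of $\{(z,p,q):p,q\in C_z\}$ which dominates $Z$. It has dimension $\dim Z+2$. Let $E$ be its image in $W\times W$. Let $\Delta\subset Z'$ be the closed set where $C_z=A+B$ with $A,B$ effective, $p\in A$ and $q\in B$.

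The image of $Z'$ in $\overline R_d\times W\times W$ has dimension greater than $\dim E$. Hence the fibre of $Z'$ over a general $(p,q)\in E$ has a component $T$ on which $C_z$ is non-constant and generically integral. We claim that $T\cap\Delta$ has codimension one in $T$.

If not, a general complete intersection curve in $T$ misses $\Delta$. After a finite base change, it carries a family of two-pointed stable maps $f:\Sigma\to CP^n$, whose sections map to $p$ and $q$. The map $f$ is generically finite, so both sections have negative self-intersection.

Suppose that in every fibre the two sections meet the same component. Contracting the other components gives a $CP^1$-bundle with two disjoint negative sections. This is impossible, since the self-intersections of disjoint sections add up to zero. So in some fibre a node separates the marked points. By stability both sides have positive degree, and we get a point of $\Delta$. This contradiction proves the claim.

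Thus $\Delta$ has a component of dimension $\dim Z+1$ which dominates $E$. Its fibres over $Z$ have dimension at most two, so its image $D$ is a divisor of broken cycles. Since $E$ maps onto both factors $W$, at a general point of this component we have $p,q\notin W_0$. ∎

The next statement is our main tool.

**Proposition 2.** *Let $P$ be a projective $G$-variety, and let $Z\subset P\times\overline R_d$ be irreducible, closed and invariant. Let $Z^{\rm lin}\subset Z$ be the set where the cycle is supported on lines. Then*
$$\dim Z^{\rm lin}\ge\dim Z-(d-1).\tag{3}$$

**Proof of Proposition 2.** Let $c$ be the number of components, counted with multiplicity, of the general member of $Z$. If $c=d$ there is nothing to prove. Otherwise the components have degrees $d_1\ge\dots\ge d_c$ with $d_1\ge2$.

Addition of cycles is a finite morphism. Choose a component $\tilde Z$ of the inverse image of $Z$ in $P\times\prod\overline R_{d_i}$ which maps onto $Z$. It is invariant because $G$ is connected.

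The translates of an integral curve other than a line pass through three general points. They therefore form a family of dimension at least $3n-3\ge2n-1$, and Lemma 1 applies to $\tilde Z\to\overline R_{d_1}$. The image of the resulting divisor is an irreducible invariant divisor in $Z$ whose members have more than $c$ components. After at most $d-1$ such steps, all components are lines. ∎

It remains to count unions of lines. The pairs $(F,\ell)$ with $\ell$ a line in $M_F$ form a variety of dimension $v+n+\iota-4$. Let $x(F,\ell)$ be the least integer $x\ge0$ such that the lines of $M_F$ meeting $\ell$ form a family of dimension at most $\iota-1+x$.

**Lemma 3.** *Let $x\ge1$ and $1\le\iota d\le2n-5$. The pairs with $x(F,\ell)=x$ have codimension at least $n-1+x(d-1)$.*

Let $\mathcal X=\{(F,p):p\in M_F\}$. Let $\mathcal Y\subset\mathcal X$ be the closed set where the lines of $M_F$ through $p$ form a family of dimension at least $\iota-1$. We write $Y\subset M$ for its fibre. When $\iota=1$, $Y$ is the union of the lines in $M$, and $Y\ne M$ by (F4).

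**Lemma 4.** *Let $M$ be as in Theorem 1. If $\iota=2$, then $Y$ is empty. If $\iota=1$, then every rational curve in $M$ meets only finitely many lines. In particular, the only rational curves in $Y$ are lines.*

The first assertion is known from [6], and the last is a theorem of Beheshti and Riedl [16]. Lemmas 3 and 4 are proved in Appendices A and B.

## 4 Dimension of the Moduli Spaces

We write $R_d(M;\Gamma)$ for the set of members of $R_d(M)$ which meet $\Gamma$.

**Proposition 5.** *For $M$ as in Theorem 1 and every $d\ge1$,*
$$\dim R_d(M;p)\le\iota d-2\qquad\text{for every }p\in M\setminus Y,\tag{4}$$
$$\dim R_d(M;\Gamma)\le\iota d-1\qquad\text{for every rational curve }\Gamma\subset M.\tag{5}$$

**Proof of Proposition 5.** For $d=1$ this follows from Lemma 4. For $d\ge2$ it suffices to prove (4), together with (5) when $\iota=1$ and $\Gamma$ is a line. Indeed, in all other cases $\Gamma\cap Y$ is finite by Lemma 4. We then apply (4) at the points of $\Gamma\setminus Y$, and (5) to a line through each point of $\Gamma\cap Y$.

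*Inequality (4) for $\iota d\le2n-5$.* Suppose it fails for general $F$. The pairs $(F,p)\notin\mathcal Y$ at which it fails form an invariant constructible set. We thus obtain irreducible closed invariant sets $S\subset\mathcal X$ and $Z\subset S\times\overline R_d$ with
$$\dim S\ge v,\qquad S\not\subset\mathcal Y,\qquad\dim Z\ge\dim S+\iota d-1,$$
such that $p\in C\subset M_F$ for all $(F,p,C)\in Z$. By (3),
$$\dim Z^{\rm lin}\ge\dim S+(\iota-1)d.\tag{6}$$
We divide $Z^{\rm lin}$ according to the maximum $x$ of $x(F,\ell)$ over the lines $\ell$ of $C$.

If $x=0$, we start from a line $\ell_1\subset C$ through $p$. All lines through $p$ meet $\ell_1$, so they have at most $\iota-1$ parameters. Off the proper closed subset $S\cap\mathcal Y$, they have at most $\iota-2$. Hence $(F,p,\ell_1)$ has at most $\dim S+\iota-2$ parameters. Each further line adds at most $\iota-1$, for a total of at most $\dim S+(\iota-1)d-1$.

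If $x\ge1$, we start from a line which attains the maximum, add the other lines, and choose $p$ last. By Lemma 3, the total is at most
$$\big[v+n+\iota-4-(n-1)-x(d-1)\big]+(d-1)(\iota-1+x)+1=v+(\iota-1)d-1.$$
Both counts contradict (6).

*Inequality (5) for a line, with $\iota=1$ and $d\le2n-6$.* If it fails, we obtain in the same way a set $S$ of pairs $(F,\ell)$ with $\dim S\ge v$, and a set $Z$ of triples $(F,\ell,C)$ with $C$ meeting $\ell$ and $\dim Z\ge\dim S+d$. By (3), $\dim Z^{\rm lin}\ge\dim S+1$.

Now $\ell\cup C$ is a connected union of at most $d+1$ lines. Define $x$ as before, using all these lines. The part of $Z^{\rm lin}$ with $x=0$ has finite fibres over $S$. By Lemma 3, applied with $d+1$ in place of $d$, a part with $x\ge1$ has dimension at most
$$v+n-3-(n-1+xd)+xd<v.$$
This is again a contradiction.

*The remaining degrees.* We fix $M$ and use induction on $d$. Let $Z$ be the closure of an irreducible family which violates (4), or which violates (5) for a line $\ell$ with $\iota=1$. In the remaining degrees this gives $\dim Z\ge2n-5$. By (F2) the members of $Z$ are not free, so they sweep out a variety of dimension at most $n-2$. By Lemma 1, the broken cycles in $Z$ form a set of dimension $\dim Z-1$.

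Let such a cycle have distinct components of degrees $d_1,\dots,d_c$. Either $c\ge2$ or $d_1<d$. In the case of (4), we start from a component through $p$. By induction the number of parameters is at most
$$(\iota d_1-2)+\sum_{i\ge2}(\iota d_i-1)\le\iota d-3<\dim Z-1.$$
In the case of (5), we start from a component which meets $\ell$, and get at most
$$\sum_i(d_i-1)\le d-2<\dim Z-1.$$
These contradictions complete the proof. ∎

**Corollary 6.** *Every component of $R_d(M)$ has dimension $\rho_d$, and its general member is free if $\iota d\ge2$. The connected cycles of degree $d$ in $M$ whose distinct components are rational curves of degrees $d_1,\dots,d_c$ form a family of dimension at most*
$$\rho_d-\iota\Big(d-\sum d_i\Big)-(c-1).\tag{7}$$

**Proof of Corollary 6.** For $\iota d=1$ the first assertion is (F4). Otherwise, let a component $Z$ sweep out $W$. By Lemma 4, $W\not\subset Y$. Applying (4) at a general point of $W$ gives $\dim Z+1-\dim W\le\iota d-2$. By (F1), this forces $W=M$ and $\dim Z=\rho_d$. The general member is free by (F2). Finally, (7) is the sum of $\rho_{d_1}$ and the bounds (5) for the other components. ∎

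## 5 Irreducibility of the Moduli Spaces

Put $d_0=3-\iota$. For $d\ge d_0$, let $U_d$ be the space of one-pointed free maps of degree $d$ which are birational onto their images. We will prove:

(I$_d$) $R_d(M)$, and hence $U_d$, is irreducible.

(II$_d$) If $d>d_0$, the general fibre of $U_d\to M$ is irreducible.

Statement (I$_1$) is (F4). By a *chain of type* $(d_1,\dots,d_r)$ we mean a stable map from a chain of rational curves whose components are free and map birationally onto distinct curves of these degrees.

By (F5), $U_d\neq\emptyset$ for $d_0\le d\le n$. More than one curve of such a degree passes through a general point. Otherwise, sending a point to its curve would give a non-constant rational map which is defined along a general free curve and contracts it. This is impossible because ${\rm Pic}\,M=\mathbb Z$. We can therefore attach curves at general points. By (F3), $U_d\ne\emptyset$ for all $d\ge d_0$, and chains of all types with $d_i\ge d_0$ exist.

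For low degrees we use three known facts.

- An integral curve of degree $d$ spanning a $b$-plane is $(d-b+2)$-regular [17].
- By Castelnuovo's argument, its arithmetic genus is at most $\binom{d-b+1}2$.
- The union of two $m$-regular curves with finite intersection is $2m$-regular [18, Section 1].

Recall also that a $(k+1)$-regular curve $C$ imposes exactly $\chi(\mathcal O_C(k))$ conditions on $V$.

**Proof of (I$_d$) for $2\le d\le k+1$.** Let $C\in R_d$ have arithmetic genus $g$ and span a $b$-plane. It imposes $kd+1-g$ conditions on $V$.

Suppose $C$ is singular, and put $t=d-b\ge1$. Curves spanning a $b$-plane have codimension $(n-b)t$ in $R_d$. The singular ones among them have codimension at least $b-2$, because they are projections of a rational normal curve from a centre which meets its secant variety. Since $n-b\ge t-1$ and $n\ge5$,
$$(n-b)t+b-2\ge(t-1)^2+n-2>\tbinom{t+1}2\ge g.$$
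So the pairs $(F,C)$ with $C\subset M_F$ singular form a set of dimension less than $v+\rho_d$. The pairs with $C$ smooth form an irreducible variety of dimension $v+\rho_d$.

It follows that the general member of each component of $R_d(M)$ is smooth and spans a plane of dimension $\min(d,n)$. Such a curve is 2-regular if $d\le n$. It is 3-regular if $d=n+1$, and in that case $k=n\ge5$. In both cases, the union of two distinct such curves imposes
$$2(kd+1)-{\rm length}(C\cap C')\tag{8}$$
conditions on $V$.

By (8), the triples $(F,C,C')$ with $C,C'\subset M_F$ disjoint and of this kind form an irreducible variety. By (5), these pairs are dense in $R_d(M)\times R_d(M)$. Thus the monodromy over $\mathbb PV$ is transitive on ordered pairs of components of $R_d(M)$. It cannot carry a pair of equal components to a pair of distinct ones, so there is only one component. ∎

**Proof of (II$_d$) for $d_0<d\le n$.** For general $(F,p)$, the fibre of $U_d$ has pure dimension $\iota d-2>0$, and rational normal curves are dense in it.

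Consider in $CP^n$ the pairs of distinct rational normal curves $C,C'$ through $p$ whose intersection has length $1+s$. Since $C$ is cut out by quadrics, $s\le2d-1$. Put $j=\min(s,d)$. A subscheme of $C$ of length $j+1$ containing $p$ depends on $j$ parameters. All summands of the normal bundle of $C'$ in $CP^n$ have degree at least $d$. Containing this subscheme therefore imposes $j(n-1)$ conditions on a curve $C'$ through $p$.

For $s\ge1$ these pairs thus have codimension at least $j(n-2)>s$. By (8), the quadruples $(F,p,C,C')$ with $s\ge1$ have smaller dimension than those with $s=0$. The latter form an irreducible variety of dimension $\dim\mathcal X+2(\iota d-2)$. Hence the pairs with $s=0$ are dense in the square of the general fibre. The same monodromy argument, now over $\mathcal X$, proves the claim. ∎

For higher degrees we fix $M$ and use induction on $d$.

**Proof of (I$_d$) for $d\ge k+2$.** Here $\rho_d\ge2n-3$, so Lemma 1 applies to the closure of any component of $R_d(M)$. We take for $W_0$ a proper closed set containing all non-free curves of degree at most $d$.

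By (7), the general member of the divisor $D$ is a sum of two distinct integral curves. (The other possibility in (7), a multiple of one curve, would force $d=2$.) Both curves are free, by the choice of $W_0$. Therefore the corresponding component of $\overline{\mathcal M}_{0,0}(M,d)$ contains a chain of some type $(i,d-i)$, with $d_0\le i\le d/2$.

The chains of this type form an open subset of $U_i\times_MU_{d-i}$. This product is smooth over $U_i$, so it is irreducible by (I$_i$) and (II$_{d-i}$). By (F3), all chains of this type lie on one component, and on no other.

We have $d\ge7$ if $\iota=1$, and $d\ge6$ if $\iota=2$. So $d-i\ge2d_0$, and there is a chain of type $(i,\,d-i-d_0,\,d_0)$. Smoothing one node or the other gives chains of types $(i,d-i)$ and $(d-d_0,d_0)$. Since the stack is smooth at this chain, the component does not depend on $i$. ∎

**Proof of (II$_d$) for $d\ge n+1$.** Fix a general point $p$. Consider the chains of type $(d_0+1,\,d-d_0-1)$ with a marked point on the first component mapping to $p$. Both degrees exceed $d_0$, so these chains form an irreducible family by induction.

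By (F3) they are smooth points of the fibre of evaluation. They therefore single out one component of the fibre of $U_d\to M$, and this component is invariant under monodromy. By (I$_d$) the monodromy is transitive, so there is no other component. ∎

**Proof of Theorem 1.** We have found the dimension and proved irreducibility. The vanishing of $H^1$ follows from Corollary 6 and (F4). The general member is smooth for $d\le k+1$, as shown above. For $d\ge k+2$ we have $d-n\ge d_0$, so we can glue a very free curve of degree $n$ to a free curve of degree $d-n$. By (F3), the general member is then very free and smooth.

Let $\iota=2$. We show by induction that every fibre of $\overline{\mathcal M}_{0,1}(M,d)\to M$ has dimension at most $2d-2$. By (4), the $m$-fold covers of integral curves contribute at most
$$(2d/m-2)+(2m-2)\le2d-2.$$
Maps with reducible domain contribute at most
$$(2d_1-2)+1+(2d_2-2)=2d-3.$$
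The stack $\overline{\mathcal M}_{0,1}(M,d)$ is the zero locus of a section of a bundle of rank $kd+1$ on the smooth stack $\overline{\mathcal M}_{0,1}(CP^n,d)$. By our bound it has the expected dimension, so it is Cohen–Macaulay. Its fibres over the smooth variety $M$ are equidimensional, and hence evaluation is flat. ∎

## 6 Geometrical Interpretation of Correlation Functions

**Proof of Theorem 2.** Let $\mathcal U\subset\overline{\mathcal M}_{0,r}(M,d)$ be the open set of embeddings of $CP^1$ with $H^1(f^*T_M)=0$. It is smooth of dimension $\rho_d+r$, and the virtual class restricts to its fundamental class.

For a stable map outside $\mathcal U$ there are two possibilities.

1. Its cycle is broken, singular or obstructed. By (7) and Theorem 1, such cycles have fewer than $\rho_d$ parameters.
2. Its cycle is smooth but some component of the domain is contracted. Then two marked points have the same image.

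So the image of the complement of $\mathcal U$ in $(CP^n)^r$ has dimension less than $\rho_d+r$, however large the complement itself may be. By Kleiman's transversality theorem, $\prod\Lambda_i$ misses this image, and its inverse image in $\mathcal U$ is finite and reduced. The invariant is the number of points in this inverse image. ∎

**Proof of Theorem 3.** Here $a_d=\rho_d+3=2d+n-1$. The maps which cover an integral curve $m$ times have
$$\rho_{d/m}+2m+1=a_d-2(m-1)(d/m-1)$$
parameters. The points of $Q_d$ whose $N$ forms have a greatest common divisor of degree $j\ge1$ have $a_{d-j}+j=a_d-j$ parameters. Hence $\dim Q_d=a_d$, and $Q_d$ is a complete intersection of degree $k^{kd+1}$.

Its components correspond to $m=1$ and $m=d$, and each of these families is irreducible by Theorem 1. The general point of each is a free map, at which $Q_d$ is smooth. A generically reduced complete intersection is reduced.

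Each condition $f(z_j)\in H_j$ defines a hyperplane in $CP^{N(d+1)-1}$. A solution with a common factor of degree $j\ge1$ would give a map of degree $d-j$ satisfying at least $a_d-j$ of the conditions. Since $a_d-j>a_{d-j}$, Kleiman's theorem excludes this. The same theorem shows that the remaining solutions are reduced, and that they lie in any prescribed dense open subset of $Q_d$. So the number of solutions on each component is its degree.

Let $\mathcal S$ be the tautological bundle on the Grassmannian of lines, and let $\xi,\eta$ be the Chern roots of $\mathcal S^*$. The component of covers is the birational image of $\mathbb P(\mathcal S^{\oplus(d+1)})$ over the variety of lines in $M$. Its degree is therefore
$$\int_{Gr(2,N)}c_{k+1}({\rm Sym}^k\mathcal S^*)\,c(\mathcal S)^{-(d+1)}.$$
The integral of a symmetric polynomial $\phi(\xi,\eta)$ is the coefficient of $\xi^{N-1}\eta^{N-2}$ in $(\xi-\eta)\phi$. This gives (2). ∎

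For example, on $M_6^4$ formula (2) gives
$$\mu_d=32\Big(10(d+1)\tbinom{d+2}2-7\tbinom{d+3}3\Big).$$
Then $\mu_1=1024=4^5$, as it must be. For $d=2$, the value $4^9=262144$ in (1) consists of $258624$ parametrized conics and $3520$ double covers of lines.

We can now give an exact meaning to the bound of [1]. For general $M_N^k$ with $N\ge6$, *the scheme $Q_d$ has dimension $a_d$ for every $d$ if and only if $k\le N-2$.* Case B is Theorem 3. Case A follows from [8] and the same count of common factors. In case C, the covers of lines have $2d+N-3>a_d$ parameters when $d\ge2$. In case D, the constant maps with a common factor of degree $d$ have $d+N-2>a_d$ parameters.

## 7 Conclusion

Our main result is that the rational curves of each degree on a very general $M_N^{N-2}$ or $M_N^{N-1}$ form an irreducible family of the expected dimension. Together with [8] and the threefold results [5, 10], this proves the conjecture of Coskun, Harris and Starr in the whole Fano range. The bound $k\le N-2$ is the exact range in which the toric compactification has the expected dimension, while the enumerative meaning of the quantum ring extends to $k=N-1$.

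For $k=N-1$, we have not shown that a single Zariski open set of hypersurfaces works for all $d$ at once. We also say nothing about the dimension of $R_d(M)$ for $k\ge N$, which includes Clemens' conjecture. There, (3) loses more dimensions than the count of lines can recover.

## Appendix A  Lines Meeting a Given Line

We prove Lemma 3. Sorting the families by their linear span is an idea of Pukhlikov [19]. We use Hopf's inequality $\dim AB\ge\dim A+\dim B-1$, valid for non-zero spaces of sections of line bundles on an irreducible variety.

Fix $\ell=\{y=0\}$ in coordinates $(w,y)\in\mathbb C^2\oplus\mathbb C^{n-1}$. Let $V_\ell$ be the space of forms vanishing on $\ell$. Write $F=\sum_{j=1}^kF_j$, with $F_j$ of bidegree $(k-j,j)$.

A line $\ell'\ne\ell$ which meets $\ell$ is spanned by vectors $(\tau,0)$ and $(w,y)$. It determines a point $([\tau],[y])\in CP^1\times CP^{n-2}$. Expanding $F(\tau+\lambda w,\lambda y)$ in $\lambda$, we see that $\ell'\subset M_F$ amounts to the triangular system
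$$F_j(\tau,y)+(\text{terms linear in }F_1,\dots,F_{j-1})=0,\qquad1\le j\le k.$$

If $x(F,\ell)=x\ge1$, there is an irreducible family $\Lambda$ of such lines of dimension $\delta=n-k+x$. Let its points $[y]$ span a $b$-plane $\Pi$, and put $u=n-2-b$. The plane $\Pi$ has $(b+1)u$ parameters. A line with $[y]\in\Pi$ has $b+2$ parameters, or $b+1$ if $[\tau]$ is fixed. In particular $x\le b+2$.

By Hopf's inequality, $s$ general members of $\Lambda$ impose at least $\min(s,h_j)$ conditions on $F_j$, where
$$h_j=\begin{cases}jb+1+(k-j)&\text{if }[\tau]\text{ varies on }\Lambda,\\ jb+1&\text{if }[\tau]\text{ is constant.}\end{cases}$$

Consider all data consisting of a plane $\Pi$, of $s$ lines satisfying these rank inequalities (with a common $[\tau]$ in the second case), and of a form $F\in V_\ell$ vanishing on these lines. Suppose the data have at most $\dim V_\ell+\kappa$ parameters. Each $F$ under consideration has an $s\delta$-dimensional family of such data, so these forms have codimension at least $s\delta-\kappa$.

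For $b\ge1$ we will show that this codimension is at least
$$\theta:=n-1+x(2n-6),$$
which is enough since $d\le2n-5$.

*Case 1: $b\ge1$ and $[\tau]$ varies.* Take $s=k+2b-1$, so that $h_j\ge s$ for $j\ge2$. The form $F_1$ also accounts for $s$ conditions. Indeed, either it vanishes on $CP^1\times\Pi$, which is $k(b+1)\ge s$ conditions, or it imposes a non-trivial equation on each of the $s$ lines. So we may take $\kappa=(b+1)u+s(b+2)-sk$, and
$$s\delta-\kappa=sx+(s-b-1)u.$$
Since $k\ge n-1$, we have $s\ge3b+u$. Therefore
$$s\delta-\kappa-\theta\ge x(b+2-u)+(2b+u-2)u-b-1.$$
The right side is linear in $x$. At $x=1$ it equals $1+u(2b+u-3)>0$. At $x=b+2$ it equals $b^2+3b+3+u(b+u-4)>0$. So it is positive for $1\le x\le b+2$.

*Case 2: $b\ge1$ and $[\tau]$ is constant.* Take $s=tb+1$ for an integer $t$. Then $\sum_j\min(s,h_j)\ge sk-b\binom t2$. So we may take $\kappa=1+(b+1)u+s(b+1)-sk+b\binom t2$, and
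$$s\delta-\kappa=x+\tfrac12bt(2x+3-t)+(t-1)bu.$$
We choose $t=2x+1$ if $b\ge2$, and $t=2x+2$ if $b=1$. In both cases the right side is at least $(2x+1)(b+u)=(2x+1)(n-2)\ge\theta$.

*Case 3: $b=0$.* Then $M_F$ contains a plane through $\ell$, and $x\le3-\iota$. This has codimension at least $\binom{k+1}2-(n-2)$.

For $\iota=1$ we need this number to be at least $n-1+2(2n-6)$. That is the inequality $(n-5)(n-6)\ge0$. For $\iota=2$ we have $x=1$ and $d\le n-3$, so we need it to be at least $2n-5$. That is the inequality $n^2-7n+14\ge0$. Both hold. ∎

## Appendix B  Lines Meeting a Rational Curve

We prove Lemma 4. In affine coordinates centred at $p$, write $F=f_1+\dots+f_k$ with $f_j$ homogeneous of degree $j$. The lines of $M_F$ through $p$ are the common zeros of the $f_j$ in $CP^{n-1}$.

Let $\iota=2$. If there are infinitely many common zeros, then some $f_j$ vanishes on an $(n-j)$-dimensional component of $\{f_1=\dots=f_{j-1}=0\}$. By Hopf's inequality this imposes at least $j(n-j)+1\ge n$ conditions on $f_j$. Since $\dim\mathcal X=v+n-1$, the set $Y$ is empty for general $F$.

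From now on let $\iota=1$, so that $k=n$.

*Step 1: no point of a general $M$ lies on $n$ distinct lines.* We choose $n$ distinct points of $CP^{n-1}$ one at a time. Suppose $s\le n-1$ of them have been chosen, and that they span a $b$-plane.

A new point outside this plane has $n-1$ parameters, and it imposes a new condition on each of the $n$ forms $f_j$.

A new point inside the plane has $b$ parameters. Some hyperplane avoids it and contains $b$ of the earlier points. Using one more hyperplane for each remaining point, we separate it from all the earlier points in every degree $j\ge s-b+1$. So it imposes at least $n-s+b\ge b+1$ new conditions.

Each point thus lowers the dimension by at least one. The pairs $(F,p)$ with $n$ lines through $p$ therefore form a set of dimension less than $v$.

*Step 2: a genus bound.* This is the variational argument of Clemens, Ein and Voisin [20], in the form used for lines by Pacienza [21].

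Let $\Phi$ be the variety of lines in a very general $M$, and let $L$ be the Plücker bundle. Then $\dim\Phi=n-3$ and $K_\Phi=\big(\binom{n+1}2-n-1\big)L$. Let $h:B\to\Phi$ be a non-constant map from a smooth projective curve of genus $g$, and put $\beta=\deg h^*L$. We claim that
$$2g-2\ge\Big(\tbinom{n+1}2-2n+3\Big)\beta\ge2(n-2)\beta.\tag{9}$$

The normal sheaves of $h$ in $\Phi$ and in the Grassmannian fit into an exact sequence
$$0\to\mathcal N\to\mathcal N'\to h^*{\rm Sym}^k\mathcal S^*\to0.$$
The pairs $(F,h)$ form countably many families. By generic smoothness, for very general $F$ the map $h$ follows every first-order deformation of $F$. Hence the restriction map $V\to H^0(h^*{\rm Sym}^k\mathcal S^*)$ lifts to $H^0(\mathcal N')$.

The map $\mathfrak{gl}(N)\to V$ given by the action on $F$ is injective, because $M$ is smooth of degree at least three. We may therefore choose the lift so that, on the image of this map, it is given by the corresponding vector fields on the Grassmannian. These fields generate the tangent bundle, so $V\otimes\mathcal O_B\to\mathcal N'$ is onto. Consequently $\mathcal N$ is a quotient of $h^*\mathcal K$, where $\mathcal K=\ker(V\otimes\mathcal O\to{\rm Sym}^k\mathcal S^*)$.

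The bundle $\mathcal K$ is a quotient of a sum of copies of $\mathcal Q^*$, where $\mathcal Q$ is the universal quotient bundle. The twist $\mathcal Q^*\otimes L=\wedge^{n-2}\mathcal Q$ is globally generated. Since $\mathcal N$ has rank $n-4$, we get
$$2g-2-\deg h^*K_\Phi=\deg\mathcal N\ge-(n-4)\beta.$$
This is the first inequality in (9). The second is $n^2-7n+14\ge0$.

*Step 3.* Suppose a rational curve $\Gamma$ meets infinitely many lines. Choose an integral curve of pairs $(p,\ell)$ with $p\in\Gamma\cap\ell$ on which $\ell$ varies, and let $B$ be its normalization. By Step 1, $B$ maps onto the normalization of $\Gamma$ with degree $j\le n-1$.

A general pencil in $|L|$ separates the points of a general fibre of this map. So $B$ is birational to a curve of bidegree $(j,\beta)$ in $CP^1\times CP^1$, and $g\le(j-1)(\beta-1)$. This gives $2g-2<2(n-2)\beta$, contradicting (9).

Finally, a curve in $Y$ which is not a line meets infinitely many lines, so it cannot be rational. ∎
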